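\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{notn}[equation]{Notation}
\newtheorem{quest}[equation]{Question}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\qplus}{\mathcal Q^+}
\newcommand{\uql}{U_q(\mathfrak l)}
\newcommand{\up}{\mathfrak u_+}
\newcommand{\rhat}{\widehat R}
\newcommand{\db}{\overline\partial}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\bk}{\mathbf k}
\newcommand{\bd}{\mathbf d}
\newcommand{\act}{\triangleright}
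\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Dolbeault--Dirac Operators on Quantum Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Dolbeault--Dirac operators on a family of singular, non-homogeneous quantum spaces and prove that they define spectral triples. The family contains every quantum Schubert variety of an irreducible flag manifold, and more generally every horizontal quantum Schubert variety of an arbitrary flag manifold. The spectral triples are $0^+$-summable and satisfy Kodaira vanishing with an explicit spectral gap. Their classes form a basis of K-homology. The deformation parameter need not be close to $1$. When the Schubert variety is a whole irreducible flag manifold, we recover the complex studied by Kr\"ahmer and Tucker-Simmons.

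The proof uses no Casimir elements. We establish a Bochner--Kodaira formula for creation and annihilation operators on a quantum Schubert cell, and we deduce compactness of the resolvent from the resulting vanishing theorem by a homological argument.
\end{abstract}

\maketitle

\section{Introduction}

We first explain the problem and the main result, then discuss earlier work and what remains open. Section~\ref{sec:background} recalls quantum Schubert varieties. Section~\ref{sec:creation} contains the algebraic part of the proof and Section~\ref{sec:dirac} the analytic part. Section~\ref{sec:flag} makes the comparison with the homogeneous case, and Section~\ref{sec:cone} works out a singular example.

\subsection{Motivation}

Kr\"ahmer \cite{Kra} defined a Dolbeault--Dirac operator on each quantized irreducible flag manifold. In \cite{TS,KTS} one half of this operator was identified with the Koszul boundary operator of a quantum symmetric algebra. The goal was a spectral triple, and the missing property was compactness of the resolvent. The plan was to obtain it from a Parthasarathy formula, which expresses the square of the operator through Casimir elements. The thesis \cite[\S1.4]{TS} also asks whether the construction can be carried beyond irreducible flag manifolds.

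An argument with Casimir elements applies only to homogeneous spaces. In classical geometry the Dolbeault operator belongs to every projective variety, and one would like the noncommutative theory to reach subvarieties too. The irreducible closed subspaces of a quantum flag manifold are its quantum Schubert varieties. Most of them are singular: in a Grassmannian, only the rectangular Young diagrams give smooth ones. They carry no transitive quantum group action, so harmonic analysis does not reduce their Dirac operators to finite matrices. We show that the Koszul approach nevertheless gives spectral triples on them.

\subsection{The Dolbeault--Dirac operator on a quantum Schubert variety}

Let $G/P$ be a flag manifold of a complex simple group, and let $B$ be its quantized function $\ast$-algebra. Each minimal coset representative $w\in W^P$ gives an irreducible $\ast$-representation $\pi_w$ of $B$. The norm closure $C_q(X_w)$ of $\pi_w(B)$ quantizes the continuous functions on the Schubert variety $X_w$.

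Call $w$ \emph{horizontal} if the positive roots made negative by $w$ all have degree one in the grading defined by $P$. Geometrically, $X_w$ is then tangent to the horizontal distribution of $G/P$ \cite{Rob}. If $P$ is cominuscule, every $w\in W^P$ is horizontal.

For horizontal $w$ of length $m$ and for each $t>0$, we define a Hilbert complex $(\cH,\db_t)$ in degrees $0,\dots,m$, and we set $D_t=\db_t+\db_t^{\,\ast}$. The classical model is the maximal $L^2$ Dolbeault complex of $(m,\bullet)$-forms on the regular part of $X_w$. The parameter $t$ twists by a power of an ample line bundle, with exponent proportional to $\log t$.

\begin{thm}\label{thm:main}
Let $q>1$, let $w\in W^P$ be horizontal, and let $t>0$.
\begin{enumerate}[(a)]
\item $(\pi_w(B),\cH,D_t)$ is an even spectral triple, and $(1+D_t^2)^{-s}$ is of trace class for every $s>0$.
\item If $t>1$, the complex $(\cH,\db_t)$ is exact in positive degrees, and the nonzero spectrum of $D_t^2$ lies in $[t^2-1,\infty)$.
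\item Every $v\le w$ in $W^P$ is horizontal. The classes of the corresponding spectral triples form a $\bbZ$-basis of $K^0(C_q(X_w))$.
\item Suppose that $P$ is cominuscule and $X_w=G/P$. Then, for an explicit $t$, the complex $(\cH,\db_t)$ is boundedly isomorphic to the $L^2$ closure of the Dolbeault complex of the quantum flag manifold.
\end{enumerate}
\end{thm}

The four parts are Theorems~\ref{thm:compact}, \ref{thm:kodaira}, \ref{thm:khom} and~\ref{thm:flag}, respectively. The compact quantum groups for $q$ and $q^{-1}$ are isomorphic, so taking $q>1$ rather than $0<q<1$ is only a convention.

\subsection{Technical tools}

The proof has three steps. First, the antiholomorphic vector fields tangent to $X_w$ become inner in the representation $\pi_w$. They are commutators with unbounded creation operators $y_1,\dots,y_m$. These generate a Koszul algebra and satisfy quadratic-constant relations with their adjoints.

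Second, these relations give a Bochner--Kodaira formula. Its gradient term is positive by a Hodge--Riemann relation for quantum antisymmetric tensors, which we prove for all $q>1$. A truncation argument then replaces H\"ormander's exhaustion by pseudoconvex domains. This step takes care of the singularities.

Third, we resolve the trivial line bundle by sums of positive line bundles. The resolution transports a homotopy for large $t$ to a homotopy of comparable norm for smaller $t$, at the cost of a finite-rank error. Iteration gives compactness and summability.

\subsection{Previous work}

The differential calculus on irreducible quantum flag manifolds is due to Heckenberger and Kolb \cite{HK}, and its K\"ahler theory was initiated by \'O Buachalla \cite{OB}. The published proofs of compactness that we know of compute the spectrum. They cover projective spaces \cite{DS,DD,DOS1} and the rank two Lagrangian Grassmannian \cite{Mat2,DOW}. Matassa \cite{Mat1} studied the obstruction to a Parthasarathy formula in general.

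The closest earlier results are the noncommutative Kodaira vanishing theorem \cite{OSR} and the work of Das, \'O Buachalla and Somberg \cite{DOS2}. The latter obtains spectral gaps for twisted operators on irreducible quantum flag manifolds when $q$ is close to $1$. We know of no earlier Dolbeault--Dirac operators on singular quantum Schubert varieties. For the classical $L^2$ theory of singular varieties see \cite{PS,Rup,Bei,BP}.

Several ingredients are borrowed. The representations $\pi_w$ are Soibelman's \cite{Soi,SD,NT}, and their connection with quantum Schubert cells is studied in \cite{KOY,Tan}. Relations of the form \eqref{eq:wick} are the Wick relations of \cite{BS,JSW}. Writing $\db$ as a commutator with creation operators is familiar from the Moyal plane \cite{NS}. The induction in Proposition~\ref{prop:HR} is modelled on the proof of the mixed Hodge--Riemann relations in \cite{Tim}. The $L^2$ method is H\"ormander's \cite{Hor}, and Lemma~\ref{lem:transfer} is an instance of homological perturbation.

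\subsection{Questions and future work}

We do not compute the spectrum of $D_t$, and we treat neither non-horizontal Schubert varieties nor forms of arbitrary bidegree. Two questions seem especially natural. The first has a positive answer in the example of Section~\ref{sec:cone}.

\begin{quest}
For a positive integral twist by $L^n$, is the index of $D_t$ the dimension of the space of sections of $\omega_{X_w}\otimes L^n$ on the classical Schubert variety?
\end{quest}

\begin{quest}
Is there a full $L^2$ de Rham complex on the quantum Schubert variety that computes the intersection cohomology of $X_w$?
\end{quest}

\subsection{Standard notation}

We use the conventions of \cite[Ch.~2]{TS}, with $q>1$. Thus $U=U_q(\mathfrak g)$ has $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$ and carries the compact real form. The subalgebras generated by the $E_i$ and by the $F_i$ are $U^+$ and $U^-$. The positive cone of the root lattice is $\qplus$. All $U$-modules are finite-dimensional of Type~1, with invariant inner products that are antilinear in the first variable.

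The R-matrix $\cR=\sum r^-\otimes r^+$ is $q^{(\wt,\wt)}$ times a series in the spaces $U^-_{-\gamma}\otimes U^+_\gamma$ with constant term $1$. The braiding $\rhat=\tau\cR$, where $\tau$ is the flip, satisfies $\rhat_{M,M'}^{\,\ast}=\rhat_{M',M}$.

\section{Quantum groups and Schubert varieties}\label{sec:background}

This section fixes notation and collects the known facts that we need.

\subsection{Quantized function algebras}

Let $A$ be the Hopf $\ast$-algebra spanned by the matrix coefficients $c_{\xi,\eta}(X)=(\xi,X\eta)$. The algebra $U$ acts on it by $X\act c_{\xi,\eta}=c_{\xi,X\eta}$. We call $c_{\xi,\eta}$ a \emph{highest coefficient} if $\eta$ is a highest weight vector.

Let $\mathfrak l$ be the Levi factor of a proper standard parabolic. Let $d$ be the least common multiple of the numbers $d_s=(\alpha_s,\alpha_s)/2$ over the simple roots $\alpha_s$ outside $\mathfrak l$, and put $\omega=\sum_s(d/d_s)\omega_s$. The \emph{degree} of an element $\beta$ of the root lattice is the integer $(\omega,\beta)/d$.

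\begin{notn}
For $n\in\bbZ$, let $\cB_n\subseteq A$ be the subspace on which $\uql$ acts through its one-dimensional representation of weight $n\omega$. Put $\cB=\bigoplus_n\cB_n$ and $B=\cB_0$. For $n\ge0$, let $\Gamma_n\subseteq\cB_n$ be the space of highest coefficients of $V(n\omega)$. Then $\Gamma=\bigoplus_n\Gamma_n$ is the quantized homogeneous coordinate ring of $G/P$.
\end{notn}

\begin{lem}\label{lem:ring}
\begin{enumerate}[(a)]
\item $A$ is spanned by the products $ff'^\ast$ with $f,f'$ highest coefficients.
\item $\Gamma$ is Noetherian and generated by $\Gamma_1$. Each $\Gamma_n$ has a basis $\{s_i\}$ with $\sum_i s_is_i^\ast=1$.
\item $\cB$ is a flat left $\Gamma$-module.
\end{enumerate}
\end{lem}

\begin{proof}
The module $V(\nu)\otimes V(\nu')^\ast$ is generated by the tensor product of a highest and a lowest weight vector. Its defining relations say that this vector has weight $\nu-\nu'$ and is killed by $F_i^{(\nu,\alpha_i^\vee)+1}$ and $E_i^{(\nu',\alpha_i^\vee)+1}$ \cite[\S23.3]{Lus}. So every weight vector of a module is the image of such a generator, which gives (a). In the same way $\cB$ is spanned by the spaces $\Gamma\Gamma_n^\ast$, and cyclicity shows that multiplication $\Gamma\otimes\Gamma_n^\ast\to\cB$ is injective.

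Multiplication in $\Gamma$ is the Cartan product, so $\Gamma_1$ generates. The R-matrix relations among the generators are triangular, so $\Gamma$ is Noetherian by \cite[Proposition~I.8.17]{BG}. The identity in (b) is unitarity of the conjugate corepresentation of $V(n\omega)$. It shows that the free modules $\Gamma\Gamma_n^\ast$ increase with $n$, and (c) follows.
\end{proof}

\subsection{Soibelman's representations}

Let $w=s_{i_1}\cdots s_{i_m}$ be a reduced expression of an element of $W^P$. Let $\pi=\pi_w=\pi_{i_1}\otimes\dots\otimes\pi_{i_m}$ be Soibelman's representation of $A$ on $\ell^2(\bbZ_+)^{\otimes m}$. The roots $\gamma_j=s_{i_m}\cdots s_{i_{j+1}}(\alpha_{i_j})$ are exactly the positive roots made negative by $w$.

Let $H$ be the algebraic span of the standard basis vectors, where $e_{n_1}\otimes\dots\otimes e_{n_m}$ is given the weight $\sum_j n_j\gamma_j$. Write $e_0$ for the basis vector of weight zero. For a weight $\nu$, let $K_\nu$ act on vectors of weight $\beta$ in $H$ by $q^{(\nu,\beta)}$.

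\begin{prop}\label{prop:soibelman}
\begin{enumerate}[(a)]
\item For weight vectors $\xi$ and $\eta$, the operator $\pi(c_{\xi,\eta})$ is homogeneous of weight $\wt\eta-w^{-1}\wt\xi$. The restriction of $\pi$ to $B$ is irreducible, and $K_{-2\omega}\in\pi(B)$.
\item Let $\xi\in V(\lambda)$ be a highest weight vector and let $\eta_0\neq0$ have weight $w^{-1}\lambda$. Then $\pi(c_{\xi,\eta})=0$ for $\eta\perp U^+\eta_0$, and $\pi(c_{\xi,\eta_0})$ is a nonzero multiple of $K_{w^{-1}\lambda}$.
\item The irreducible representations of $C_q(X_w)$ are the $\pi_v$ with $v\le w$ in $W^P$. List them by increasing length, and let $A_i$ be the image of $C_q(X_w)$ in the sum of the first $i$. Then the $i$th representation identifies the kernel of $A_i\to A_{i-1}$ with the compact operators.
\end{enumerate}
\end{prop}

\begin{proof}
For irreducibility, the statement on $K_{-2\omega}$, and (c), see \cite[Theorems 2.2, 3.1 and \S4]{NT} and \cite[Proposition~4.3]{RY}. The rest follows from the case of $SU_q(2)$ by induction on $m$, using
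\[
\pi_{w's_i}(c_{\xi,\eta})=\sum_\zeta\pi_{w'}(c_{\xi,\zeta})\otimes\pi_i(c_{\zeta,\eta}).
\]
In (b), only vectors $\zeta$ in the Demazure module $U^+\eta_0'$ belonging to $w'$ contribute. They generate $U^+\eta_0$ under the $i$th copy of $U_q(\mathfrak{sl}_2)$. When $\eta=\eta_0$, only $\zeta=\eta_0'$ contributes, for weight reasons.
\end{proof}

\subsection{Horizontal Schubert varieties}

\begin{lem}\label{lem:hereditary}
If $w$ is horizontal and $v\le w$ in $W^P$, then $v$ is horizontal.
\end{lem}

\begin{proof}
The positive roots made negative by $v$ have degree at least one, and their sum is $\rho-v^{-1}\rho$. So the integer $(\omega-v\omega,\rho)/d$ is at least $\ell(v)$, with equality exactly when $v$ is horizontal. This integer is strictly increasing in the Bruhat order on $W^P$. Now use a saturated chain from $v$ to $w$.
\end{proof}

\begin{notn}
From now on $w$ is horizontal. We list the roots $\gamma_j$ as $\beta_1,\dots,\beta_m$ in order of nondecreasing height, and put $\beta_0=0$. Let $\mu=w^{-1}\rho$, so that $(\mu,\beta_i)<0$ for $i\ge1$. Fix a unit vector $\eta_0\in V(\rho)$ of weight $\mu$, and put $M=U^+\eta_0$. We grade $M$ by the degree of $\wt-\mu$, and we grade $H$ by the degree of the weight. The degree operator on $H$ is $N$.
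\end{notn}

\begin{lem}\label{lem:demazure}
The degree zero part of $M$ is $\bbC\eta_0$. The degree one part $V$ has an orthonormal basis $\eta_1,\dots,\eta_m$ with $\wt\eta_i=\mu+\beta_i$.
\end{lem}

\begin{proof}
Choose a PBW basis of $U^+$ in which the root vectors $E_{\beta_i}$ come first. The remaining root vectors $E_\gamma$ kill $\eta_0$, because $\mu+\gamma$ is not a weight. So $M$ is spanned by monomials in the $E_{\beta_i}$ applied to $\eta_0$. Finally $E_{\beta_i}\eta_0\ne0$ by $\mathfrak{sl}_2$ theory, since $(\mu,\beta_i)<0$.
\end{proof}

\section{Creation and annihilation operators}\label{sec:creation}

Here we realize $H$ as a Fock space over $V$. We derive the commutation relations, describe the algebra generated by the creation operators, and prove the positivity property on which the analysis rests.

\subsection{Commutation relations}

\begin{dfn}
Put $x(\eta)=\pi(c_{\xi,\eta})$ and $x_i=x(\eta_i)$, where the highest weight vector $\xi\in V(\rho)$ is scaled so that $x_0=K_\mu$. For $1\le i\le m$ let
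\[
g_i=(1-q^{2(\mu,\beta_i)})^{1/2},\qquad \tilde g_i=(q^{-2(\mu,\beta_i)}-1)^{1/2}.
\]
The \emph{creation operator} $y_i\colon H\to H$ is defined by
\[
x_i=g_i\,y_ix_0=\tilde g_i\,x_0y_i .
\]
It has weight $\beta_i$. Its formal adjoint $y_i^\ast$ is the \emph{annihilation operator}. We also put $\hat y_i=q^{(\rho,\beta_i)}y_i$.
\end{dfn}

For an operator $T$ on a tensor square we write $T_{ik,jl}=(\eta_i\otimes\eta_k,T(\eta_j\otimes\eta_l))$.

\begin{prop}\label{prop:wick}
There is an invertible self-adjoint operator $T$ on $V\otimes V$ such that
\begin{align}
y_i^\ast y_j&=\delta_{ij}+\sum_{k,l}T_{ik,jl}\;y_ky_l^\ast,\label{eq:wick}\\
\hat y_i\hat y_j^\ast&=-\delta_{ij}+\sum_{k,l}(T^{-1})_{kj,li}\;\hat y_l^\ast\hat y_k.\label{eq:antiwick}
\end{align}
Moreover:
\begin{enumerate}[(a)]
\item $T_{ik,jl}=0$ unless $\beta_i-\beta_l=\beta_j-\beta_k\in\qplus$, and $T_{ij,ji}=q^{(\beta_i,\beta_j)}$.
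\item For a suitable choice of the $\eta_i$, the matrix of $T$ is continuous in $q$ and tends to the flip as $q\to1$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\kappa=q^{(\rho,\rho)}$, and let $u$ be the unitary matrix of coefficients of $V(\rho)$. The relation $\rhat u_1u_2=u_1u_2\rhat$ gives $u_1^\ast\rhat u_1=u_2\rhat u_2^\ast$. Take the matrix element between $\eta'\otimes\xi$ and $\eta\otimes\xi$. Since $\rhat(\zeta\otimes\xi)=q^{(\wt\zeta,\rho)}\xi\otimes\zeta$, we get
\[
x(\eta')^\ast x(\eta)=\kappa^{-1}\sum x(r^-\eta)\,x((r^+)^\ast\eta')^\ast .
\]
The equality $\cR^{-1}=(\mathrm{id}\otimes S^{-1})\cR$ gives $\sum r^-r'^-\otimes S(r'^+)r^+=1$, where primes mark a second copy of $\cR$. Substituting $r'^-\eta$ for $\eta$ and $S(r'^+)^\ast\eta'$ for $\eta'$ therefore yields
\[
x(\eta)x(\eta')^\ast=\kappa\sum x(S(r^+)^\ast\eta')^\ast\,x(r^-\eta).
\]
Now $x$ vanishes on $M^\perp$, and the operators on the right do not raise weights. Using $S^2(X)=K_{-2\rho}XK_{2\rho}$, we obtain for $i,j\ge1$
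\begin{equation}\label{eq:xrel}
x_i^\ast x_j=\kappa^{-1}\sum_{k,l=0}^m\rhat_{ik,jl}\,x_kx_l^\ast,\qquad
x_ix_j^\ast=\kappa\sum_{k,l=0}^m q^{(2\rho,\beta_l-\beta_j)}(\rhat^{-1})_{kj,li}\,x_l^\ast x_k .
\end{equation}
By weights, a nonzero term has either $k,l\ge1$, or else $k=l=0$ and $i=j$.

We compute the terms of the second kind. Choose $X\in U^+_{\beta_i}$ with $X\eta_0=\eta_i$. By Lemma~\ref{lem:demazure},
\[
X(\eta_0\otimes\eta_0)=\eta_i\otimes\eta_0+q^{(\mu,\beta_i)}\eta_0\otimes\eta_i .
\]
This vector lies in the Cartan component, on which $\rhat=\kappa$. Also $\rhat_{i0,0i}=\kappa q^{(\mu,\beta_i)}$, and $(\rhat^{-1})_{0i,i0}$ is the inverse of that number. It follows that
\[
\kappa^{-1}\rhat_{i0,i0}=g_i^2,\qquad \kappa(\rhat^{-1})_{0i,0i}=-\tilde g_i^{\,2}.
\]

Let $\rhat_V$ be the compression of $\rhat$ to $V\otimes V$. The space $V$ is a subquotient of $M$ for the positive Borel subalgebra, and a subquotient of $V(\rho)/M^\perp$ for the negative one. So compression is multiplicative on each leg of $\cR$, and the compression of $\rhat^{-1}$ is $\rhat_V^{-1}$. Regard $g$ and $\tilde g$ as diagonal operators on $V$, and define
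\[
T=\kappa^{-1}(g^{-1}\otimes\tilde g)\,\rhat_V\,(g^{-1}\otimes\tilde g).
\]
Multiplying \eqref{eq:xrel} on both sides by $x_0^{-1}$ gives \eqref{eq:wick} and \eqref{eq:antiwick}. Part (a) follows from the form of $\cR$.

For (b), realize $V(\rho)$ for all $q\ge1$ on one vector space, so that the actions, inner products and braidings are continuous in $q$ and $\rhat=\tau$ at $q=1$ \cite[\S3.3]{TS}. For each $q\ge1$ the space $U^+_{\beta_i}\eta_0$ is a line spanned by finitely many continuously varying vectors. Hence $\eta_i$ can be chosen continuously. The ratios $\tilde g_k/g_i$ have finite nonzero limits as $q\to1$, and (b) follows.
\end{proof}

Next we show that the creation operators implement vector fields.

\begin{prop}\label{prop:covariance}
There are elements $X_i\in U^+_{\beta_i}$ and $\ell_{ij}\in K_{\beta_j}U^+_{\beta_i-\beta_j}\subseteq\uql$, with $\ell_{ii}=K_{\beta_i}$, such that
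\begin{equation}\label{eq:covariance}
y_i\pi(f)=\pi(X_i\act f)+\sum_j\pi(\ell_{ij}\act f)\,y_j\qquad\text{for all }f\in A.
\end{equation}
They satisfy $\Delta X_i=X_i\otimes1+\sum_j\ell_{ij}\otimes X_j$ and $\Delta\ell_{ij}=\sum_k\ell_{ik}\otimes\ell_{kj}$.
\end{prop}

\begin{proof}
Let $f=c_{\xi',\eta'}$ with $\xi'$ a weight vector. Since $\rhat(\xi'\otimes\xi)=q^{(\rho,\wt\xi')}\xi\otimes\xi'$, we have
\[
x(\eta)\pi(f)=q^{-(\rho,\wt\xi')}\sum\pi(r^+\act f)\,x(r^-\eta).
\]
For $0\le i,j\le m$ put $L_{ij}=K_{-\mu}\sum(\eta_j,r^-\eta_i)\,r^+$. Multiply the last equation by $x_0^{-1}$ and apply Proposition~\ref{prop:soibelman}(a). This gives
\[
x_0^{-1}x_i\,\pi(f)=\sum_{j=0}^m\pi(L_{ij}\act f)\,x_0^{-1}x_j .
\]
Take $X_i=\tilde g_i^{-1}L_{i0}$ and $\ell_{ij}=\tilde g_i^{-1}\tilde g_jL_{ij}$. The coproducts follow from $L_{00}=1$ and $(\mathrm{id}\otimes\Delta)\cR=\cR_{13}\cR_{12}$, because $U^-$ preserves $M^\perp$.
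\end{proof}

\begin{cor}\label{cor:commutator}
If $f$ is a highest coefficient of $V(\nu)$, then $y_i\pi(f)=q^{(\nu,\beta_i)}\pi(f)y_i$. If $f\in\cB_n$, then
\[
y_i\pi(f)-q^{nd}\pi(f)y_i=\pi(X_i\act f).
\]
The right-hand side is bounded, and it vanishes for $f\in\Gamma_n$.
\end{cor}

\subsection{The quantum symmetric algebra}

Let $\mathcal S$ be the algebra generated by the creation operators. For $\bk\in\bbZ_+^m$ put $y^\bk=y_1^{k_1}\cdots y_m^{k_m}$, and let $z_i=q^{(\beta_i,\beta_i)}$.

\begin{prop}\label{prop:pbw}
\begin{enumerate}[(a)]
\item The vectors $y^\bk e_0$ form an orthogonal basis of $H$, and
\[
\|y^\bk e_0\|^2=\prod_{i=1}^m\prod_{a=1}^{k_i}(1+z_i+\dots+z_i^{a-1}).
\]
\item $H$ is a free $\mathcal S$-module with generator $e_0$.
\item $\mathcal S$ is the quadratic algebra on $V$ with relation space $\ker(1+T)$. It is Koszul, and its relations have the form
\begin{equation}\label{eq:straighten}
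y_jy_i=q^{(\beta_i,\beta_j)}y_iy_j+\sum_{i<k\le l<j}c^{kl}_{ij}\,y_ky_l,\qquad i<j.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $H^{(i)}$ be the joint kernel of $y_1^\ast,\dots,y_i^\ast$. By Proposition~\ref{prop:wick}(a), the operators $y_j$ with $j\ge i$ preserve $H^{(i-1)}$, and $y_i^\ast y_i=1+z_iy_iy_i^\ast$ on $H^{(i-1)}$. Hence
\[
y_i^\ast y_i^av=(1+z_i+\dots+z_i^{a-1})\,y_i^{a-1}v\qquad\text{for }v\in H^{(i)}.
\]
Applying this for $i=1,\dots,m$ in turn gives the orthogonality and the norms. These vectors span $H$ by a dimension count in each weight.

If $f$ is a highest coefficient, the weights of $\pi(f)$ lie in $\qplus$, so $\pi(f)^\ast e_0\in\bbC e_0$. By Lemma~\ref{lem:ring}(a) and irreducibility, the vectors $\pi(f)e_0$ therefore span $H$. By Corollary~\ref{cor:commutator}, a weight element of $\mathcal S$ that kills $e_0$ kills all of them. This proves (b).

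Equation \eqref{eq:wick} gives $(y_ky_le_0,y_jy_ie_0)=(1+T)_{kl,ji}$. So the quadratic relations form the space $\ker(1+T)$, and expansion in the orthogonal basis gives \eqref{eq:straighten}. These relations reduce every word to ordered monomials, which are independent. Thus $\mathcal S$ is a PBW algebra, and hence Koszul \cite[Ch.~4, Theorem~3.1]{PP}.
\end{proof}

\subsection{Antisymmetric tensors}

\begin{dfn}
Let $T_i$ denote $T$ acting in the slots $i$ and $i+1$ of a tensor power of $V$. The space of \emph{antisymmetric $p$-tensors} is
\[
\Lambda_p=\{\zeta\in V^{\otimes p}\mid T_i\zeta=-\zeta\text{ for }1\le i<p\}.
\]
For $p\ge1$ put $T_{[p]}=T_1\cdots T_p$. On $\Lambda_p\otimes V$ define the Hermitian form $\cE_p(\zeta,\zeta')=(\zeta,T_p\zeta')$, and write $\cE_p(\zeta)=\cE_p(\zeta,\zeta)$.
\end{dfn}

Koszul duality gives $\dim\Lambda_p=\binom mp$. Since $T$ is only a compression of a braiding, we cannot assume the braid relation for it. The next lemma is the substitute.

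\begin{lem}\label{lem:cross}
The operator $T_{[p]}$ maps $\Lambda_p\otimes V$ bijectively onto $V\otimes\Lambda_p$. For $\zeta,\zeta'\in\Lambda_p\otimes V$ we have
\[
(\zeta,T_{[p]}\zeta')=(-1)^{p-1}\cE_p(\zeta,\zeta'),\qquad (T_{[p]}\zeta,T_1^{-1}T_{[p]}\zeta)=\cE_p(\zeta).
\]
\end{lem}

\begin{proof}
Let $r=\sum r_{jk}\eta_j\otimes\eta_k\in\Lambda_2$, so that $\sum r_{jk}\,y_i^\ast y_jy_ky_le_0=0$ for all $i$ and $l$. Move $y_i^\ast$ to the right with \eqref{eq:wick}. The result is
\[
(1+T_1+T_1T_2)(r\otimes\eta_l)\in V\otimes\Lambda_2 .
\]
Hence $T_1T_2(\Lambda_2\otimes V)\subseteq V\otimes\Lambda_2$. Applying this to each adjacent pair of slots gives $T_{[p]}(\Lambda_p\otimes V)\subseteq V\otimes\Lambda_p$, and the dimensions agree.

The first identity holds because $T_1,\dots,T_{p-1}$ act as $-1$ on $\zeta$. Likewise $T_2,\dots,T_p$ act as $-1$ on $T_{[p]}\zeta$. So the left-hand side of the second identity is $(-1)^{p-1}(T_{[p]}\zeta,\zeta)=\cE_p(\zeta)$.
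\end{proof}

We can now prove the Hodge--Riemann relation.

\begin{prop}\label{prop:HR}
The form $\cE_p$ is positive definite on the orthogonal complement of $\Lambda_{p+1}$ in $\Lambda_p\otimes V$. Consequently, if $\mathsf P$ is the orthogonal projection onto $\Lambda_{p+1}$, then
\[
\cE_p(\zeta)+\|\mathsf P\zeta\|^2\ge0\qquad\text{for all }\zeta\in\Lambda_p\otimes V .
\]
\end{prop}

\begin{proof}
The second statement follows from the first, since $T_p=-1$ on $\Lambda_{p+1}$. We prove the first for all $q>1$ at once, by induction on $p$.

We claim that $\cE_p$ is nondegenerate. For $p=1$ this is the invertibility of $T$. Let $p>1$, and let $\zeta=\sum_i\eta_i\otimes\zeta_i$ lie in the radical. By Lemma~\ref{lem:cross}, $\zeta$ is orthogonal to $V\otimes\Lambda_p$. So each $\zeta_i\in\Lambda_{p-1}\otimes V$ is orthogonal to $\Lambda_p$. But
\[
0=\cE_p(\zeta)=\sum_i\cE_{p-1}(\zeta_i),
\]
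so $\zeta=0$ by the inductive hypothesis.

Now let $q$ vary in $[1,\infty)$. The space $\Lambda_p$ is the joint kernel of continuously varying operators and has constant dimension, so it varies continuously. At $q=1$, the form $\cE_p$ is $1/p$ times the inner product on the complement of $\Lambda_{p+1}$. It is nondegenerate on that complement for every $q$, so it remains positive definite.
\end{proof}

\section{The Dolbeault--Dirac operator}\label{sec:dirac}

After defining the operator, we prove the vanishing theorem and bound the dimension of the kernel. We then deduce compactness of the resolvent and identify the K-homology classes as a basis.

\subsection{Definition of the operator}

A \emph{cochain of degree $p$} is a linear map $\varphi$ from $\Lambda_p\otimes H$ to the direct product of the graded pieces of $H$. In other words, it is an arbitrary infinite matrix. We extend it to $V^{\otimes p}\otimes H$ by zero on $\Lambda_p^\perp\otimes H$. It is \emph{finite} if only finitely many entries are nonzero. Finite sums of homogeneous operators on $H$ act on cochains from both sides.

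\begin{dfn}
For a cochain $\varphi$ of degree $p$, define maps on $V^{\otimes(p+1)}\otimes H$ by
\[
(\sL\varphi)(\eta_i\otimes\zeta\otimes v)=\hat y_i\,\varphi(\zeta\otimes v),\qquad
(\sR\varphi)(\zeta\otimes\eta_i\otimes v)=\varphi(\zeta\otimes y_iv).
\]
For $t>0$, the \emph{Dolbeault operator} is
\[
\db_t\varphi=\bigl(\sL\varphi+(-1)^{p+1}t\,\sR\varphi\bigr)\big|_{\Lambda_{p+1}\otimes H}.
\]
Let $\cH=\bigoplus_{p=0}^m\cH^p$ be the Hilbert space of Hilbert--Schmidt cochains. We give $\db_t$ its maximal domain $\{\varphi\in\cH\mid\db_t\varphi\in\cH\}$. The \emph{Dolbeault--Dirac operator} is $D_t=\db_t+\db_t^{\,\ast}$.
\end{dfn}

This is a two-sided Koszul differential. We have $\db_t^{\,2}=0$, because $\sL$ and $\sR$ commute and both the $y_i$ and the $\hat y_i$ satisfy the relations $\Lambda_2$. The operator $\db_t$ is closed and densely defined. So $D_t$ is self-adjoint on $\Dom\db_t\cap\Dom\db_t^{\,\ast}$, with $\|D_t\varphi\|^2=\|\db_t\varphi\|^2+\|\db_t^{\,\ast}\varphi\|^2$ \cite{BL}. It is odd for the parity of $p$. Finite cochains lie in its domain.

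\begin{lem}\label{lem:lipschitz}
\begin{enumerate}[(a)]
\item For $b\in B$, left multiplication by $\pi(b)$ preserves $\Dom D_t$ and has bounded commutator with $D_t$.
\item For $f\in\cB_n$ write $\varphi f=\varphi\circ(1\otimes\pi(f))$. The map $\varphi\mapsto\db_{tq^{nd}}(\varphi f)-(\db_t\varphi)f$ is $t$ times a bounded operator that does not depend on $t$. It vanishes if $f\in\Gamma_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (b), and the analogue of (a) for $\db_t$, follow from Corollary~\ref{cor:commutator}. Taking adjoints gives the analogue of (a) for $\db_t^{\,\ast}$.
\end{proof}

\subsection{The Bochner--Kodaira formula}

Let $\varphi$ be a finite cochain of degree $p\ge1$. We view $(\sR\varphi)^\ast$ as an element of $\Lambda_p\otimes V$, and $(\sL\varphi)^\ast$ as an element of $V\otimes\Lambda_p$, with finite matrices as coefficients. We extend $\cE_p$ to such elements using the Hilbert--Schmidt inner product. Put
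\[
\psi=T_{[p]}^{-1}(\sL\varphi)^\ast,\qquad\chi=(\sR\varphi)^\ast .
\]
Both lie in $\Lambda_p\otimes V$ by Lemma~\ref{lem:cross}. The difference $\psi-t\chi$ plays the role of the covariant derivative of $\varphi$.

\begin{prop}\label{prop:bochner}
With this notation, $(\db_t\varphi)^\ast=(-1)^p\,\mathsf P(\psi-t\chi)$ and
\begin{equation}\label{eq:bochner}
\|\db_t^{\,\ast}\varphi\|^2=(t^2-1)\|\varphi\|^2+\cE_p(\psi-t\chi).
\end{equation}
Moreover $\cE_p(\psi)\ge0$.
\end{prop}

\begin{proof}
The first formula holds because $\mathsf PT_{[p]}=(-1)^p\mathsf P$. Next, we have $\db_t^{\,\ast}\varphi=\sL^\ast\varphi+(-1)^pt\,\sR^\ast\varphi$, where
\[
(\sL^\ast\varphi)(\zeta\otimes v)=\sum_i\hat y_i^\ast\varphi(\eta_i\otimes\zeta\otimes v),\qquad
(\sR^\ast\varphi)(\zeta\otimes v)=\sum_i\varphi(\zeta\otimes\eta_i\otimes y_i^\ast v).
\]
Relation \eqref{eq:wick} gives
\[
\|\sR^\ast\varphi\|^2=\|\varphi\|^2+\Tr\bigl((\sR\varphi)\,T_p\,(\sR\varphi)^\ast\bigr)=\|\varphi\|^2+\cE_p(\chi).
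\]
Relation \eqref{eq:antiwick} and Lemma~\ref{lem:cross} give
\[
\|\sL^\ast\varphi\|^2=-\|\varphi\|^2+\Tr\bigl((\sL\varphi)\,T_1^{-1}(\sL\varphi)^\ast\bigr)=-\|\varphi\|^2+\cE_p(\psi).
\]
In particular $\cE_p(\psi)\ge0$. Finally, $\sL$ commutes with $\sR^\ast$ in degrees $p\ge1$, so
\[
\operatorname{Re}(\sL^\ast\varphi,\sR^\ast\varphi)=\operatorname{Re}(\sR\varphi,\sL\varphi)=(-1)^{p-1}\operatorname{Re}\cE_p(\chi,\psi).
\]
Combining the three identities gives \eqref{eq:bochner}.
\end{proof}

We do not know that finite cochains form a core for $D_t$. The last assertion of Proposition~\ref{prop:bochner}, which is a form of pseudoconvexity, makes this unnecessary.

\begin{thm}\label{thm:kodaira}
Let $t>1$ and $p\ge1$. If $\alpha\in\cH^p$ and $\db_t\alpha=0$, then $\alpha=\db_tu$ for some $u\in\cH^{p-1}$ with
\[
\|u\|\le(t^2-1)^{-1/2}\|\alpha\|.
\]
Hence the nonzero spectrum of $D_t^2$ lies in $[t^2-1,\infty)$.
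\end{thm}

\begin{proof}
Give $\Lambda_p$ the degree $p$. Then $\db_t$ preserves the degree of a cochain as a map of graded spaces. So we may work with cochains that are homogeneous of one fixed degree in this sense.

Let $P_n$ be the projection of $H$ onto the degrees at most $n$, acting on cochains from the left. We have $P_n\db_t=P_n\db_tP_n$. The homogeneous cochains with $\varphi=P_n\varphi$ therefore form a finite-dimensional complex, with differential $P_n\db_t$ and adjoint $\db_t^{\,\ast}$.

For such a $\varphi$ of degree $p$, split $\cE_p(\psi-t\chi)$ according to the degree in the target of $\sL\varphi$ and $\sR\varphi$. The part of degree $n+1$ is $\cE_p(\psi)$ for the cochain $(P_n-P_{n-1})\varphi$, so it is nonnegative. The remaining part is at least $-\|P_n\db_t\varphi\|^2$ by Proposition~\ref{prop:HR}. Thus
\[
\|P_n\db_t\varphi\|^2+\|\db_t^{\,\ast}\varphi\|^2\ge(t^2-1)\|\varphi\|^2 .
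\]
Finite-dimensional Hodge theory now gives $u_n$ with $P_n\db_tu_n=P_n\alpha$ and with the required bound. Let $u$ be a weak limit point of the $u_n$. Each entry of $\db_tu$ depends on finitely many entries of $u$, so $\db_tu=\alpha$.
\end{proof}

\subsection{Holomorphic sections}

\begin{prop}\label{prop:sections}
There is a constant $C$ such that the kernel of $\db_t$ on $\cH^0$ has dimension at most $C(1+\log t)^m$ for all $t\ge1$.
\end{prop}

\begin{proof}
The kernel consists of the Hilbert--Schmidt operators $\varphi$ with $t\varphi y_i=\hat y_i\varphi$ for all $i$. Its homogeneous elements span a dense subspace, and each of them is determined by $\varphi e_0\in H$. For $\varphi\neq0$, let $\bk$ be the lexicographically largest exponent occurring in $\varphi e_0$.

The sum in \eqref{eq:straighten} involves only exponents that are lexicographically smaller than that of $y_iy_j$. So the leading term of $\varphi(y_i^re_0)=t^{-r}\hat y_i^r\varphi e_0$ is a fixed nonzero constant times
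\[
t^{-r}q^{r(\rho,\beta_i)+r\sum_{l<i}(\beta_i,\beta_l)k_l}\;y_1^{k_1}\cdots y_i^{k_i+r}\cdots y_m^{k_m}e_0 .
\]
By Proposition~\ref{prop:pbw}(a), the basis vector here has norm at least $z_i^{rk_i/2}\|y_i^re_0\|$. Since $\varphi$ is bounded, letting $r\to\infty$ gives
\[
\tfrac12(\beta_i,\beta_i)k_i+\sum_{l<i}(\beta_i,\beta_l)k_l+(\rho,\beta_i)\le\log_qt .
\]
By induction on $i$, each $k_i$ is at most a constant times $1+\log t$. The dimension is bounded by the number of possible exponents $\bk$.
\end{proof}

\subsection{Compactness of the resolvent}

\begin{dfn}
A \emph{parametrix} for $\db_t$ is a pair $(h,\Pi)$ of bounded operators on $\cH$ with the following properties. The operator $h$ has degree $-1$ and preserves $\Dom\db_t$, the operator $\Pi$ has finite rank, and
\[
\db_th+h\db_t=1-\Pi\quad\text{on }\Dom\db_t .
\]
We write $h_p$ for the restriction of $h$ to $\cH^p$.
\end{dfn}

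\begin{lem}\label{lem:count}
If $(h,\Pi)$ is a parametrix with $\|h\|\le\varepsilon$, then the spectral projection of $|D_t|$ for the interval $[0,1/(2\varepsilon))$ has rank at most $\rank\Pi$.
\end{lem}

\begin{proof}
If $\varphi\in\Dom D_t$ is orthogonal to the range of $\Pi$, then
\[
\|\varphi\|^2=(\db_t^{\,\ast}\varphi,h\varphi)+(\varphi,h\db_t\varphi)\le2\varepsilon\|\varphi\|\,\|D_t\varphi\|.\qedhere
\]
\end{proof}

For $t\ge2$, Theorem~\ref{thm:kodaira} and Proposition~\ref{prop:sections} provide a first parametrix. Let $h$ be the projection onto $\ker\db_t$ followed by the solution of least norm, and let $\Pi$ be the projection onto the kernel in degree zero. Then
\begin{equation}\label{eq:start}
\|h\|\le2/t,\qquad\rank\Pi\le C(1+\log t)^m .
\end{equation}
We will improve this parametrix by means of a resolution.

Fix $n\ge1$, and let $F_\bullet$ be the minimal graded free resolution of the right $\Gamma$-module $\Gamma/\Gamma_{\ge n}$. Each $F_r$ has finite rank. Let $n_{r,i}$ be the degrees of its generators, so that $F_0=\Gamma$, $n_{1,i}=n$, and $n_{r,i}\ge n$ for $r\geq1$. The differentials are matrices $S_r$ over $\Gamma$, and we may take $S_1$ to be the row $(s_i)$ from Lemma~\ref{lem:ring}(b). Since $\Gamma/\Gamma_{\ge n}$ is an iterated extension of trivial modules,
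\[
\rank F_r\le\dim(\Gamma/\Gamma_{\ge n})\cdot\dim\operatorname{Tor}_r^\Gamma(\bbC,\bbC).
\]
Hence $b_n=\sum_{r=1}^{m+1}\rank F_r$ grows at most polynomially in $n$.

By Lemma~\ref{lem:ring}, the module $\cB$ is flat and $\Gamma_n\cB=\cB$. So $F_\bullet\otimes_\Gamma\cB$ is an exact complex of free modules ending in degree zero, and it is contractible. Thus there are homogeneous matrices $\Sigma_r$ over $\cB$ with
\[
\Sigma_1=S_1^\ast,\qquad S_1\Sigma_1=1,\qquad\Sigma_rS_r+S_{r+1}\Sigma_{r+1}=1 .
\]

\begin{lem}\label{lem:transfer}
Let $t>0$, and let $E_r$ be the direct sum over $i$ of the complexes $(\cH,\db_{tq^{dn_{r,i}}})$. Suppose that a parametrix $(h^r,\Pi^r)$ of $E_r$ is given for each $r\ge1$. Then $\db_t$ has a parametrix $(h',\Pi')$ with $\rank\Pi'\le\sum_{r=1}^{m+1}\rank\Pi^r$ and
\[
\|h'_p\|\le\|h^1_p\|\Bigl(1+\sum_{a=1}^{p-1}(C_nt)^a\,\|h^2_{p-1}\|\cdots\|h^{a+1}_{p-a}\|\Bigr).
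\]
The constant $C_n$ depends neither on $t$ nor on the given parametrices.
\end{lem}

\begin{proof}
Regard elements of $E_r$ as row vectors. On $E_r$ put
\[
\delta\varphi=\varphi S_{r+1},\qquad\sigma\varphi=\varphi\Sigma_r,\qquad\partial=(-1)^r\db,
\]
with $\sigma=0$ on $E_0$. Then $\delta^2=0$ and $\delta\sigma+\sigma\delta=1$. By Lemma~\ref{lem:lipschitz}(b), $\delta$ anticommutes with $\partial$, and $\beta=\partial\sigma+\sigma\partial$ is $t$ times a fixed bounded operator on each $E_r$. These are identities on all cochains, and $\beta$ commutes with $\partial$. So $\delta$, $\sigma$ and $\beta$ preserve the maximal domains, and we work on the algebraic direct sum of these domains.

Put $\bd=\partial+\delta$. Then $\bd\sigma+\sigma\bd=1+\beta$. The operator $\beta$ commutes with $\bd$, and it is nilpotent because it raises the cochain degree. So $\sigma(1+\beta)^{-1}$ is a contracting homotopy for $\bd$. Let $\mathbf p\colon E_+=\bigoplus_{r\ge1}E_r\to E_0$ be its component in $E_0$. The homotopy identity gives
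\[
\partial\mathbf p+\mathbf p\bd=0\ \text{ on }E_+,\qquad\mathbf p\delta=1\ \text{ on }E_0 .
\]

On $E_+$ put $h=\bigoplus(-1)^rh^r$ and $\Pi=\bigoplus\Pi^r$. The operators $h\delta$ and $\delta h$ lower the cochain degree, so we can define
\[
\mathbf h=h(1+\delta h)^{-1}=(1+h\delta)^{-1}h .
\]
Using $\delta^2=0$ and $\delta\bd+\bd\delta=0$, we compute
\[
(1+h\delta)(\bd\mathbf h+\mathbf h\bd)(1+\delta h)=\bd h+h\bd=(1+h\delta)(1+\delta h)-\Pi .
\]
Set $h'=-\mathbf p\mathbf h\delta$ on $E_0$. It follows that $\db_th'+h'\db_t=1-\Pi'$, where
\[
\Pi'=\mathbf p(1+h\delta)^{-1}\Pi(1+\delta h)^{-1}\delta .
\]
The map $(1+\delta h)^{-1}\delta$ sends $E_0$ into $E_1\oplus\dots\oplus E_{m+1}$, which bounds the rank. Explicitly,
\[
h'=-\sum_{a\ge0}\sigma\beta^a(h\delta)^{a+1}.
\]
The map $\delta\colon E_0\to E_1$ is an isometry and $\sigma\colon E_1\to E_0$ is its adjoint. This gives the norm estimate.
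\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:compact}
For all $t>0$ and $s>0$, the operator $(1+D_t^2)^{-s}$ is of trace class. In particular, $(\pi_w(B),\cH,D_t)$ is an even spectral triple.
\end{thm}

\begin{proof}
Fix $n$. We define parametrices $(h(l,t),\Pi(l,t))$ for all $t\ge2$ by induction on $l$. For $l=0$ use \eqref{eq:start}. For $l+1$ apply Lemma~\ref{lem:transfer} to the direct sums of the parametrices at step $l$.

Put $\varepsilon_p(l)=\sup_{t\ge2}t\,\|h_p(l,t)\|$. Then $\varepsilon_p(0)\le2$ and
\[
\varepsilon_p(l+1)\le q^{-nd}\,\varepsilon_p(l)\Bigl(1+\sum_{a=1}^{p-1}C_n^a\,\varepsilon_{p-1}(l)\cdots\varepsilon_{p-a}(l)\Bigr).
\]
We claim that $\varepsilon_p(l)=O(q^{-ndl})$. For $p=1$ the sum is empty, so this is immediate. If the claim holds below $p$, then the product over $l$ of the factors in parentheses converges, and the claim holds for $p$.

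Each step multiplies the bound on the rank by at most $b_n$ and multiplies the relevant values of $t$ by a bounded factor. So for fixed $t\ge2$, equation \eqref{eq:start} gives
\begin{equation}\label{eq:final}
\|h(l,t)\|=O(q^{-ndl}),\qquad\rank\Pi(l,t)=O\bigl(b_n^l(1+l)^m\bigr)=O\bigl((2b_n)^l\bigr).
\end{equation}
For arbitrary $t>0$, take $n$ so large that $tq^{nd}\ge2$. One more application of Lemma~\ref{lem:transfer} then gives parametrices for $\db_t$ that satisfy \eqref{eq:final}.

By Lemma~\ref{lem:count}, the spectral projection of $|D_t|$ for $[0,\lambda]$ has rank $O(\lambda^{\theta_n})$, where
\[
\theta_n=\frac{\log(2b_n)}{nd\log q}.
\]
Since $b_n$ grows polynomially, $\theta_n\to0$ as $n\to\infty$. This proves the first statement, and Lemma~\ref{lem:lipschitz}(a) completes the proof.
\end{proof}

\subsection{A basis for K-homology}

\begin{thm}\label{thm:khom}
Fix $t>0$. The classes of the Dolbeault--Dirac operators of the elements $v\le w$ of $W^P$ form a $\bbZ$-basis of $K^0(C_q(X_w))$.
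\end{thm}

\begin{proof}
These classes exist by Lemma~\ref{lem:hereditary}, Proposition~\ref{prop:soibelman}(c) and Theorem~\ref{thm:compact}. Let $e\in C_q(X_w)$ be the projection onto $\bbC e_0$. The commutators $[y_i,e]$ have rank one, so $[D_t,e]$ is bounded. The pairing of $[D_t]$ with $[e]$ is therefore the index of $eD_te$.

On $e\cH$ we have $e\db_te=\pm t\,\sR$. This is the dual of the Koszul complex $\Lambda_\bullet\otimes\mathcal S$, and it is an orthogonal sum of finite-dimensional complexes. Since $\mathcal S$ is Koszul, the index is $1$. The same holds for each $v\le w$.

Proposition~\ref{prop:soibelman}(c) gives exact sequences
\[
0\to K^0(A_{i-1})\to K^0(A_i)\to\bbZ,
\]
in which the last map is the pairing with a minimal projection of the ideal. The $i$th Dolbeault--Dirac class is defined on $A_i$ and maps to $1$. The result follows by induction on $i$.
\end{proof}

\section{Relation to previous work of Kr\"ahmer and Tucker-Simmons}\label{sec:flag}

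In this section $P$ is cominuscule, with excluded simple root $\alpha_s$, and $w=w_0w_{0,\mathfrak l}$ is the longest element of $W^P$. We show that our complex is then the usual one. The $\beta_i$ are now all of the radical roots. Their sum is $n_0\omega$ for an integer $n_0$, and $\mu=\rho-n_0\omega$. We put $t=q^{n_0d}$, so that $x_0=K_\rho t^{-N}$.

\subsection{The homogeneous Dolbeault complex}

Let $\up=\ad(\uql)E_s\subseteq U^+$. This space is spanned by the quantum root vectors of the radical roots, and it generates the quantum symmetric algebra $S_q(\up)$ \cite[\S3.5.5]{TS}. The Dolbeault complex of the quantum flag manifold is
\[
\Omega^p=\Hom_{\uql}(\Lambda_q^p\up,A),\qquad(\db u)(X\otimes Z)=X\act u(Z).
\]
On each Peter--Weyl component, $\db$ is the transpose of the Koszul boundary operator $\eth$ of \cite[\S4.2]{TS}. We give $\Omega^p$ the norm $\|u\|^2=\sum_Z\int u(Z)^\ast u(Z)$. Here $\int$ is the Haar state and $Z$ runs over an orthonormal basis for some inner product on $\Lambda^p_q\up$. Different inner products give equivalent norms.

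\begin{lem}\label{lem:psi}
The map $\eta_i\mapsto X_i$ identifies $V$ with $\up$ and $\Lambda_p$ with $\Lambda^p_q\up$. For $Z\in\Lambda^p_q\up$ of weight $\beta$, define
\[
(\Psi u)(Z\otimes v)=q^{(\rho,\beta)}\pi(u(Z))\,x_0v .
\]
Then $\Psi\db=\db_t\Psi$, and $\|\Psi u\|$ is equivalent to $\|u\|$.
\end{lem}

\begin{proof}
For $X\in\up$, the component of $\Delta X$ of bidegree $(1,0)$ is $X\otimes1$. By the PBW theorem, an element of $U^+$ of degree one is uniquely of the form $\sum_ia_iE_{\beta_i}$, with $a_i\in U^+\cap\uql$ and $E_{\beta_i}\in\up$. It has the same property only if $\Delta a_i=a_i\otimes1$, that is, only if the $a_i$ are scalars. So $X_i\in\up$ by Proposition~\ref{prop:covariance}. Also $X_i\ne0$, since $y_i$ does not commute with $K_{-2\omega}\in\pi(B)$.

Let $r=\sum r_{ij}X_i\otimes X_j\in\Lambda_q^2\up$, so that $\sum r_{ij}X_iX_j=0$. The part of its coproduct of bidegree $(1,1)$ gives
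\begin{equation}\label{eq:mixed}
\sum_{i,j}r_{ij}(X_i\ell_{jk}+\ell_{ik}X_j)=0\qquad\text{for all }k .
\end{equation}
Applying \eqref{eq:covariance} twice, we see that $\sum r_{ij}y_iy_j$ commutes with $\pi(B)$. It has degree two and commutes with $K_{-2\omega}$, so it vanishes. Thus $\Lambda^2_q\up\subseteq\Lambda_2$, and the dimensions agree.

Write \eqref{eq:mixed} in $\up\cdot\uql\cong\up\otimes\uql$ and apply the counit to the second factor. This shows that the map $X_i\otimes Z\mapsto\sum_k\ad(\ell_{ik})Z\otimes X_k$ is $-1$ on $\Lambda_2$. By the formula for $\Delta\ell_{ik}$, the same map is $(-1)^p$ on $\Lambda_{p+1}$. Now apply \eqref{eq:covariance} to $f=u(Z)$, and use the equivariance of $u$ and the relation $t\,x_0y_i=\hat y_ix_0$. This gives $\Psi\db=\db_t\Psi$.

Choose the inner product on $\Lambda_p$ so that $\sum_Zu(Z)^\ast u(Z)$ is $\uql$-invariant for all $u\in\Omega^p$. By \cite[Theorem~5.2]{RY}, the Haar state on $B$ is proportional to $\Tr(\pi_{w_0}(\cdot)K_{-2\rho})$. Since $\pi_{w_0}=\pi_w\otimes1$ on $B$ and $\mu=-w_{0,\mathfrak l}\rho$, it is proportional to $\Tr(\pi(\cdot)\,x_0^2)$. Hence $\|u\|=\|(\Psi u)(J\otimes1)\|$ for a fixed invertible operator $J$ on $\Lambda_p$.
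\end{proof}

\subsection{Comparison of the domains}

\begin{thm}\label{thm:flag}
The map $\Psi$ extends to a bounded isomorphism from the $L^2$ closure of $(\Omega,\db)$ onto $(\cH,\db_t)$. Hence, for any inner products on the spaces $\Lambda_q^p\up$, the operator $\db+\db^{\,\ast}$ on the quantum flag manifold has compact resolvent and is $0^+$-summable.
\end{thm}

\begin{proof}
The second statement follows from the first by transporting the parametrices \eqref{eq:final}. For the first, let $\partial_0$ be the closure of $\db_t$ on $\Psi(\Omega)$. We must show that $\partial_0=\db_t$.

The domain of $\partial_0$ is a $\pi(B)$-bimodule. The commutator $[y_i,K_{-2\omega}]$ is a nonzero multiple of $y_iK_{-2\omega}$, so the latter is bounded. Therefore $K_{-2n\omega}\to e$ and $[y_i,K_{-2n\omega}]\to[y_i,e]$ in norm. So the domain is stable under multiplication on both sides by $e$, and hence by all finite matrices.

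Embed $\Lambda_p$ as a $\uql$-submodule of some $U$-module. The maps $Z\mapsto c_{\zeta,Z}$ lie in $\Omega^p$, and $\sum_\zeta c_{\zeta,Z}^\ast c_{\zeta,Z}=\|Z\|^2$. So no nonzero $Z$ is killed by every $\pi\circ u$. It follows that $\Dom\partial_0$ contains all finite cochains. In particular, $\Psi$ has dense range, and $\partial_0^\ast$ acts by the formal adjoint $\sL^\ast\pm t\,\sR^\ast$.

The complex $\Omega$ is an orthogonal sum of finite-dimensional complexes. By the end of the proof of Lemma~\ref{lem:psi}, $\partial_0^\ast$ therefore has a core consisting of cochains $\varphi$ with components in $\pi(A)x_0$. It remains to show that these lie in $\Dom\db_t^{\,\ast}$.

Let $p_r$ be the projection onto degree $r$ in $H$, and put $a_i(r)=\Tr(y_i^\ast y_ix_0^2p_r)$. Relation \eqref{eq:wick} gives
\[
a_i(r)=\Tr(x_0^2p_r)+\sum_{k\le i}T_{ik,ik}\,q^{2(\mu,\beta_k)}a_k(r-1).
\]
The first term is summable over $r$. The diagonal coefficient of this triangular recursion is $q^{(\beta_i,\beta_i)+2(\rho,w\beta_i)}$. It is at most $1$, with equality only when $-w\beta_i$ is simple, and this happens only for the highest root $\beta_m$. So the $a_i(r)$ are summable for $i<m$ and bounded for $i=m$. Thus the Hilbert--Schmidt norms of $y_i^\ast x_0p_r$ are bounded in $r$.

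Solving the triangular system \eqref{eq:covariance} and taking adjoints gives $y_i^\ast\pi(A)\subseteq\pi(A)+\sum_j\pi(A)y_j^\ast$. Hence $\|\sL^\ast(p_r\varphi)\|$ is bounded in $r$. Let $\chi_n=\max(0,1-N/n)$. The cochains $\chi_n\varphi$ are finite and converge to $\varphi$, and
\[
\|\db_t^{\,\ast}(\chi_n\varphi)-\chi_n\partial_0^\ast\varphi\|^2=n^{-2}\sum_{r\le n}\|\sL^\ast(p_r\varphi)\|^2\longrightarrow0 .
\]
So $\varphi\in\Dom\db_t^{\,\ast}$. This proves $\partial_0^\ast\subseteq\db_t^{\,\ast}$, and therefore $\partial_0=\db_t$.
\end{proof}

\section{The Dolbeault--Dirac operator for the quadric cone}\label{sec:cone}

\subsection{Basic setup}

Take $\mathfrak g=\mathfrak{sl}_4$, exclude the root $\alpha_2$, and let $w=s_1s_3s_2$. Then $X_w$ is the Schubert divisor in the Grassmannian $\mathrm{Gr}_2(4)$. It is the quadric cone in $\bbC\mathbb P^4$ over $\bbC\mathbb P^1\times\bbC\mathbb P^1$, and it is singular at the vertex. We have $d=1$ and
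\[
\beta_1=\alpha_2,\qquad\beta_2=\alpha_1+\alpha_2,\qquad\beta_3=\alpha_2+\alpha_3 .
\]
The relations \eqref{eq:straighten} are $y_2y_1=qy_1y_2$, $y_3y_1=qy_1y_3$ and $y_3y_2=y_2y_3$.

\subsection{The index}

Let $t=q^n$ with $n\ge1$ an integer. By Theorem~\ref{thm:kodaira}, the index of $D_t$ is the dimension of its kernel in degree zero. The weight spaces of $H$ are one-dimensional, so this kernel is spanned by solutions $\varphi$ with $\varphi e_0=y^\bk e_0$. Such a $\varphi$ is a weighted shift. By Proposition~\ref{prop:pbw}(a), its weight at the basis vector with exponent $(r_1,r_2,r_3)$ is bounded above and below by constant multiples of
\[
q^{(k_1+1-n)r_1+(k_1+k_2+2-n)r_2+(k_1+k_3+2-n)r_3}.
\]
So $\varphi$ is Hilbert--Schmidt exactly when $k_1+k_2\le n-3$ and $k_1+k_3\le n-3$. Counting these exponents gives
\[
\operatorname{index}D_{q^n}=\frac{(n-1)(n-2)(2n-3)}{6}.
\]
The canonical sheaf of the quadric cone is $\mathcal O(-3)$, and this number is the dimension of the space of sections of $\mathcal O(n-3)$ on the classical variety.

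\end{document}
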